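\documentclass[notitlepage,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{algorithm}{Algorithm}
\newtheorem{assume}{Assumption}
\newtheorem{proposition}{Proposition}
\newtheorem{lem}{Lemma}[section]
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Regression with Many Sequentially Exogenous Regressors:\\ Feedback, Forward Differencing, and Efficiency Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper determines how many regressors a linear model can accommodate when
the regressors are only sequentially exogenous and no model is specified for
the feedback from past outcomes. With $T$ observations and $K$ well conditioned
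regressors, a single coefficient can be estimated consistently if and only if
$K/T\to0$. We construct a forward differencing estimator that is asymptotically
normal with the usual least squares variance whenever $K\log T/T\to0$. Least
squares itself requires $K^{2}/T\to0$. For a benchmark class of designs we
obtain the exact cost of feedback. If $K\log T/T\to\gamma<1$, the smallest
attainable asymptotic variance is $1/(T-K\log T)$, so that each regressor costs
$\log T$ observations instead of one. Beyond this threshold root-$T$ estimation
is impossible and the optimal rate is $\exp\{-(1+o(1))T/(2K)\}$. The lower
bounds apply to all estimators and hold with i.i.d.\ standard normal
disturbances.
\end{abstract}

\section{Introduction}

Regressions with dynamic data usually rest on sequential, or weak, exogeneity.
The disturbance has mean zero given current regressors and the past, but may
affect future regressors. Vector autoregressions, policy evaluations and
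adaptive experiments all have this structure; see Bonhomme (2025) for a survey.
When the number of regressors $K$ is fixed and the design is stable, the
feedback has no first order effect on least squares (Lai and Wei, 1982).
Mikusheva and S{\o}lvsten (2023) show that this changes when $K$ grows with the
sample size $T$. The least squares estimator of a single coefficient can have a
bias of order $K/T$. Conventional inference then fails unless $K^{2}/T\to0$,
and the estimator can be inconsistent if $K$ is proportional to $T$.

The available remedies restrict either the feedback or the coefficients.
Mikusheva and S{\o}lvsten (2023) allow $K$ to be proportional to $T$, provided
the regressors are the sum of a strictly exogenous component and a linear, time
invariant response to past i.i.d.\ disturbances, with finitely many or rapidly
decaying lags. Mikusheva, S{\o}lvsten and Jing (2025) treat general exclusion
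restrictions for the regressor of interest, but take the many controls to be
strictly exogenous. Lin et al.\ (2023) ask how the precision for one
coefficient depends on the extent of feedback. They prove asymptotic normality
when one regressor is subject to feedback, the others are i.i.d., and
$K^{2}\log^{2}T/T\to0$. Deshpande, Javanmard and Mehrabi (2019) assume
sparsity. Deshpande et al.\ (2018) and Khamaru et al.\ (2021) allow general
feedback, including unstable designs that we exclude, but their limit theory
keeps $K$ fixed. Shen et al.\ (2026) give a stability condition under which
estimators designed for i.i.d.\ data remain efficient. On the negative side,
Khamaru et al.\ (2021), as restated in Lin et al.\ (2023), bound from below the
error normalized by the random inverse Gram matrix. That bound requires $T$ to
be at least of order $K^{3}$ and does not require the design to be well
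conditioned.

This literature leaves a basic question open. Does sequential exogeneity by
itself, in a well conditioned design, permit consistent estimation with $K$
proportional to $T$? If not, how large may $K$ be, and how much precision is
lost? We show that the answer to the first question is no, and that consistent
estimation is possible exactly when $K/T\to0$. We then give an estimator that
is asymptotically normal with the conventional variance if $K\log T/T\to0$. All
regressors may respond to past outcomes, nonlinearly and at all lags, the
disturbances may be conditionally heteroskedastic, and no sparsity is assumed.
Finally, for a benchmark class of designs we derive matching upper and lower
bounds, including constants. The effective sample size is $T-K\log T$, compared
with $T-K$ in the classical Gaussian model. In particular the condition
$K\log T/T\to0$ cannot be weakened.

Our estimator builds on an idea of Kuersteiner and Prucha (2018), who extend
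the forward orthogonal deviations of Arellano and Bover (1995) to spatial
panels with interactive effects. They remove nuisance parameters using later
observations only, and then regroup the moment conditions by the date of the
disturbance to obtain a martingale. We apply this idea to a nuisance term that
consists of many sequentially exogenous regressors. The resulting recursion
runs backward in time. Such recursions are not new. Deshpande et al.\ (2018)
interpret their decorrelated estimator as stochastic gradient descent in
reverse order, and decompose its error into a martingale and a geometrically
contracting remainder. Jain et al.\ (2021) use reverse order updates to bound
the norm error in vector autoregressions. The contraction per observation is
that of the randomized Kaczmarz method (Strohmer and Vershynin, 2009). Our
contributions are a choice of blocks and steps that is efficient in growing
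dimension and, above all, a lower bound showing that no estimator can avoid the
remainder. The lower bound uses Le Cam's comparison of two mixtures. The
feedback in it transmits the observer's current estimation error while looking
like noise, a device reminiscent of Schalkwijk and Kailath (1966) and Kyle
(1985).

Section \ref{Example} explains the two main ideas informally. Section
\ref{Model} states the model, the estimator and the results, and Section
\ref{Conclusion} concludes. Appendix \ref{AppA} collects the assumptions on the
regressors, Appendix \ref{AppB} constructs the least favorable feedback, and
Appendix \ref{AppC} contains the remaining proofs.

\section{Example and Motivation}\label{Example}

Consider the regression
\begin{equation}
y_{t}=x_{t}'\beta+u_{t},\qquad t=1,\ldots,T,\label{model}
\end{equation}
where $x_{t}\in\mathbb{R}^{K}$ and the parameter of interest is
$\theta=r'\beta$ for a known vector $r$. As an example, let
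$x_{t+1}=Ax_{t}+\xi_{t+1}$ be a stationary vector autoregression with i.i.d.\
$N(0,I_{K})$ innovations and $\|A\|$ bounded away from one, and let $y_{t}$ be
the first element of $x_{t+1}$. Here and below $\|\cdot\|$ is the Euclidean or
spectral norm. The least squares estimator $\tilde\beta$ satisfies
\[
r'(\tilde\beta-\beta)=\sum\nolimits_{t}r'\Big(\sum\nolimits_{s}x_{s}x_{s}'\Big)^{-1}x_{t}u_{t}.
\]
The coefficient of $u_{t}$ depends on future regressors, and hence on $u_{t}$.
This is the source of the bias.

\subsection{Moment Conditions}

In Kuersteiner and Prucha (2018) the nuisance term is a loading times a factor
$f_{t}$. It is removed by an upper triangular matrix $(\pi_{st})$ that
annihilates the factor. For instruments $h_{s}$ known at date $s$,
\[
\sum\nolimits_{s}h_{s}\sum\nolimits_{t\geq s}\pi_{st}u_{t}
=\sum\nolimits_{t}\Big(\sum\nolimits_{s\leq t}h_{s}\pi_{st}\Big)u_{t}.
\]
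The right hand side is a martingale because their factors belong to every
conditioning set. The regrouping actually needs less: it is enough that
$\pi_{st}$ is known when $u_{t}$ is drawn.

In (\ref{model}) the exact analogue of their transformation is the residual of
$y_{s}$ from a least squares fit to later dates. It violates this requirement,
since the weight on $u_{t}$ depends on regressors dated after $t$. We therefore
keep the timing requirement and give up exact annihilation. Let $H$ be an
estimate of the inverse second moment matrix of $x_{t}$ from early
observations. Take a late block $\I$ of dates, put
$G=|\I|^{-1}\sum_{t\in\I}x_{t}x_{t}'$, and let
$\check\beta=\tilde\beta+|\I|^{-1}H\sum_{t\in\I}x_{t}(y_{t}-x_{t}'\tilde\beta)$.
For a date $s$ before $\I$,
\[
y_{s}-x_{s}'\check\beta=u_{s}-\sum_{t\in\I}\frac{x_{s}'Hx_{t}}{|\I|}u_{t}
-x_{s}'(I_{K}-HG)(\tilde\beta-\beta).
\]
This is a forward difference with admissible weights, plus a remainder in which
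the initial error is multiplied by $I_{K}-HG$. A block whose length is a large
multiple of $K$ shrinks the remainder by a constant factor. Repeating the step
over about $\log T$ blocks makes it negligible.

\subsection{Identification}

The following sketch, which Appendix \ref{AppB} makes rigorous, shows why about
$K\log T$ observations are lost by any method. Consider two observers, one
believing that $\beta_{1}=\delta$ and the other that $\beta_{1}=-\delta$. Both
are uncertain about the other coefficients. If their posterior means for
$\beta$ differ by $2\Delta$, their forecasts of $y_{t}$ differ by
$2x_{t}'\Delta$. Without feedback, these differences reveal who is right after
about $\delta^{-2}$ periods.

With feedback, $x_{t}$ is itself informative about $\beta$. If the observers
believe in different feedback rules, they revise their posteriors differently
on seeing $x_{t}$. The rules can be chosen so that $x_{t}$ is standard normal
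for both observers, while the revised $\Delta$ is almost orthogonal to $x_{t}$.
Their forecasts of $y_{t}$ then almost agree, and the data hardly discriminate
between them. Each revision multiplies $\|\Delta\|^{2}$ by about $1+1/K$, and
the required feedback remains weak until $\|\Delta\|^{2}$ approaches the order
$K/T$. A disagreement of size $\delta=T^{-1/2}$ can thus be concealed for about
$K\log T$ periods when $K$ is of order $T/\log T$. A disagreement of size about
$e^{-T/(2K)}$ can be concealed for the whole sample.

\section{The General Model}\label{Model}

\subsection{Specification}

The data follow (\ref{model}) with $K\leq T$. All features of the model may
depend on $T$, and limits are taken as $T\to\infty$. Let
$\F_{t}=\sigma(x_{s},y_{s}:s\leq t)$ and $\B_{t}=\F_{t-1}\vee\sigma(x_{t})$.

\begin{assume}\label{A1}
For a constant $C_{u}\geq3$ and all $t$, $E[u_{t}|\B_{t}]=0$ and
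$E[u_{t}^{4}|\B_{t}]\leq C_{u}$.
\end{assume}

We write $\sigma_{t}^{2}=E[u_{t}^{2}|\B_{t}]$. The conditions on the regressors
are Assumptions \ref{A2} and \ref{A3} in Appendix \ref{AppA}. Assumption
\ref{A2} says that the Gram matrix over any $n\geq k$ consecutive dates
approximates an unknown matrix $\Sigma$, with relative error at most
$\rho_{T}+C_{x}\sqrt{k/n}$. Proposition \ref{Prim} verifies this with
$k=\max(K,\lceil\log T\rceil)$ in leading cases, including the example above,
where $\rho_{T}=0$. Assumption \ref{A3} is the usual condition for a central
limit theorem for the scalar $r'\Sigma^{-1}x_{t}u_{t}$. Neither assumption
specifies how $x_{t}$ depends on the past.

Lower bounds are stronger when they are proved for a small class of well
behaved designs. For $\rho\in(0,1)$ the \emph{benchmark class} $\PP_{T}(\rho)$
consists of all laws with the following properties. Model (\ref{model}) and
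Assumption \ref{A1} hold with $\sigma_{t}^{2}=1$ and some
$\beta\in\mathbb{R}^{K}$. Moreover, for some nonrandom positive definite
$\Sigma$ with $(\Sigma^{-1})_{11}=1$, the vectors $w_{t}=\Sigma^{-1/2}x_{t}$
satisfy, almost surely and for all $t$,
\begin{align}
&\big\|E[w_{t}w_{t}'|\F_{t-1}]-I_{K}\big\|\leq\rho,\label{Pa}\\
&E\big[\exp\{(v'w_{t})^{2}/9\}\,\big|\,\F_{t-1}\big]\leq2\quad\text{for all unit vectors }v,\label{Pb}\\
&E\big[(\|w_{t}\|^{2}/K-1)^{2}\,\big|\,\F_{t-1}\big]\leq\rho^{2}+36/K.\label{Pc}
\end{align}
In this class the parameter of interest is $\theta=\beta_{1}$. The class
contains the classical model with i.i.d.\ Gaussian regressors and disturbances,
where least squares has variance $1/(T-K-1)$. The number $\rho$ limits how far
feedback can move the conditional second moments of the regressors.

\subsection{Estimator}

The estimator depends on integers $m,J\geq1$ and $L\geq0$ and on a step size
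$\eta\in(0,1]$. We put $N=Jm$ and require $4N+L\leq T$. Inverses of singular
matrices are read as Moore--Penrose inverses.

\begin{algorithm}\label{Alg}
(1) Divide the dates, in chronological order, into a pilot block of length $N$,
a main block $\I_{0}$, blocks $\I_{j}$ of length $m+\lfloor N/(j(j+1))\rfloor$
for $j=1,\ldots,J$, and single dates $\I_{J+1},\ldots,\I_{J+L}$. The main block
receives all dates not otherwise assigned. Let $\nu_{j}=|\I_{j}|$ for $j\leq J$
and $\nu_{j}=K$ for $j>J$.\newline
(2) Compute $H=\eta\,(N^{-1}\sum_{t\leq N}x_{t}x_{t}')^{-1}$.\newline
(3) Start from the full sample least squares estimator,
$\hat\beta_{J+L+1}=\tilde\beta$, and for $j=J+L,\ldots,0$ set
\[
\hat\beta_{j}=\hat\beta_{j+1}+\nu_{j}^{-1}H\sum\nolimits_{t\in\I_{j}}x_{t}(y_{t}-x_{t}'\hat\beta_{j+1}).
\]
(4) Report $\hat\theta=r'\hat\beta_{0}$.
\end{algorithm}

The blocks $\I_{1},\ldots,\I_{J}$ contain at most $2N$ dates, so that
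$\nu_{0}\geq T-L-3N\geq N$. Define
\begin{equation}
G_{j}=\nu_{j}^{-1}\sum_{t\in\I_{j}}x_{t}x_{t}',\qquad r_{0}=r,\qquad
r_{j+1}=(I_{K}-G_{j}H)r_{j},\qquad c_{t}=\nu_{j}^{-1}r_{j}'Hx_{t}\quad(t\in\I_{j}),\label{weights}
\end{equation}
with $c_{t}=0$ on the pilot block. Appendix \ref{MDR} shows that
\begin{equation}
\hat\theta-\theta=\sum_{t=1}^{T}c_{t}u_{t}+r_{J+L+1}'(\tilde\beta-\beta).\label{rep}
\end{equation}
Since $c_{t}$ is $\B_{t}$-measurable, the first term is a martingale transform
whatever the feedback may be.

\subsection{Consistency}

\begin{theorem}[Rate of Convergence]\label{TH1}
Suppose Assumptions \ref{A1} and \ref{A2} hold and $k/T\to0$. Let $L=0$ and
choose $(m,J,\eta)$ as in (\ref{tune1}) below, depending only on $T$, $k$ and
the constants of Assumption \ref{A2}. Then, for some constant $c>0$,
\[
\hat\theta-\theta=O_{p}\big(T^{-1/2}+e^{-cT/k}\big).
\]
\end{theorem}

The least squares bias of order $K/T$ is thus replaced by a term that is
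exponentially small in $T/k$. All our impossibility results follow from the
next finite sample bound. Let $\Phi$ be the standard normal distribution
function and $\TV(P,Q)=\sup_{B}|P(B)-Q(B)|$.

\begin{theorem}[Lower Bound]\label{TH2}
Let $4\leq K\leq T$, $\rho\in(0,1)$, $\delta>0$ and $L\in\{0,\ldots,T\}$, and
put
\[
\kappa=\frac{1}{K-2}+\sqrt{\frac{5}{(K-2)T}}.
\]
There are mixtures $\bar P_{+}$ and $\bar P_{-}$ of laws in $\PP_{T}(\rho)$
with $\theta=\delta$ and $\theta=-\delta$, respectively, such that for an
absolute constant $C$,
\begin{equation}
\TV(\bar P_{+},\bar P_{-})\leq2\Phi\big(\delta\sqrt{T-L}\big)-1
+C\,\frac{\delta}{\rho}\sqrt{\frac{T}{K}}\,e^{\kappa L/2}+CTe^{-K/2}.\label{TVbound}
\end{equation}
Every law in the two mixtures has $\Sigma=I_{K}$,
$\|\beta\|^{2}\leq\delta^{2}+4K/T$, and $u_{t}\sim N(0,1)$ independently of
$\B_{t}$.
\end{theorem}

The term $2\Phi(\delta\sqrt{T-L})-1$ is the distance generated by $T-L$
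observations from $N(\pm\delta,1)$. When the other terms are small, the last
$L$ observations add essentially nothing to it.

\begin{corollary}[Consistency]\label{COR}
Fix $\rho\in(0,1)$. An estimator of $\theta$ that is consistent uniformly over
$\PP_{T}(\rho)$ exists if and only if $K/T\to0$.
\end{corollary}

Some restriction on the feedback, such as that of Mikusheva and S{\o}lvsten
(2023), is therefore indispensable when $K$ is proportional to $T$ and the
coefficients are unstructured. Knowing the distribution of the disturbances
and a fixed bound on $\|\beta\|$ is not a substitute.

\subsection{Limit Theory}

When $\rho_{T}\to0$ we use, for given $J$, the tuning
\begin{equation}
\eta=1,\qquad\eps=\max\{\rho_{T},(kJ/T)^{1/3}\},\qquad m=\lceil\eps T/J\rceil.\label{tune2}
\end{equation}
For the stationary designs of Proposition \ref{Prim}(ii) it depends only on $K$
and $T$. Let $\hat u_{t}=y_{t}-x_{t}'\tilde\beta$ and
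$\hat V=T^{-1}\sum_{t}\min\{(Tc_{t}\hat u_{t})^{2},\eps^{-1/2}\}$.

\begin{theorem}[Asymptotic Distribution]\label{TH3}
Suppose Assumptions \ref{A1}--\ref{A3} hold with $\rho_{T}\to0$ and
$k\log T/T\to0$. Let $J=\lceil\log T\rceil$ and $L=0$, and use (\ref{tune2}).
Then
\[
\sqrt T(\hat\theta-\theta)=T^{-1/2}\sum_{t=1}^{T}r'\Sigma^{-1}x_{t}u_{t}+o_{p}(1)
\overset{d}{\to}N(0,V),
\]
and $\hat V\overset{p}{\to}V$. Hence $T(\hat\theta-\theta)^{2}/\hat V$ is
asymptotically chi-square with one degree of freedom.
\end{theorem}

This is the expansion that least squares has when $K$ is fixed. To describe
what happens for larger $K$ we use the criterion of Huber (1968). Fix
$\alpha\in(0,1/2)$. Let $\ell_{T}(\rho)$ be the infimum of all $h>0$ for which
some estimator $\bar\theta$ satisfies
\[
P(\bar\theta-\theta>h)\leq\alpha\quad\text{and}\quad P(\bar\theta-\theta<-h)\leq\alpha
\qquad\text{for all }P\in\PP_{T}(\rho).
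\]
Thus $\ell_{T}(\rho)$ is the half-length of the shortest confidence interval of
fixed length that has error probability at most $\alpha$ in each tail.

\begin{theorem}[Efficiency Bound]\label{TH4}
Suppose $K/T\leq\rho_{T}\to0$.\newline
(i) If $K\log T/T\to\gamma\in[0,1)$, then
\[
\ell_{T}(\rho_{T})=(1+o(1))\,\frac{\Phi^{-1}(1-\alpha)}{\sqrt{T-K\log T}}.
\]
Algorithm \ref{Alg} attains this bound:
$\sqrt{T-K\log T}\,(\hat\theta-\theta)\overset{d}{\to}N(0,1)$ uniformly over
$\PP_{T}(\rho_{T})$.\newline
(ii) If $\liminf K\log T/T\geq1$, then $\sqrt T\,\ell_{T}(\rho_{T})\to\infty$
and
\[
\ell_{T}(\rho_{T})=\exp\Big\{-(1+o(1))\frac{T}{2K}\Big\}.
\]
Algorithm \ref{Alg} attains this rate.\newline
In both cases the tuning, given in the proof, depends only on $T$, $K$ and
$\rho_{T}$.
\end{theorem}

For instance, if $K\sim\gamma T/\log T$, feedback inflates the smallest
attainable variance by the factor $1/(1-\gamma)$ for $\gamma<1$, and slows the
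optimal rate to $T^{-1/(2\gamma)+o(1)}$ for $\gamma>1$. This happens although
the conditional second moments of the regressors are asymptotically constant.
Sequences of laws in $\PP_{T}(\rho_{T})$ satisfy Assumptions
\ref{A1}--\ref{A3} with $V=1$, so the growth condition of Theorem \ref{TH3} is
sharp for every estimator.

\section{Conclusion}\label{Conclusion}

Sequential exogeneity supports consistent estimation of a coefficient when
$K=o(T)$, and inference with the conventional variance when $K=o(T/\log T)$.
Both ranges are attained by approximate forward differencing, and neither can
be enlarged.

The exact constants in Theorem \ref{TH4} are proved for the benchmark class and
may differ for other classes of designs. The least favorable feedback varies
over time and depends on $\beta$, so the lower bounds do not apply to
parametric or time invariant models of feedback. Finally, our tuning rules are
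designed for the asymptotic analysis, and we have not studied their choice in
small samples.

\appendix
\numberwithin{equation}{section}

\section{Appendix: Formal Assumptions}\label{AppA}

For a positive definite $\Sigma$ and a set $\I$ of consecutive dates, write
$w_{t}=\Sigma^{-1/2}x_{t}$ and $S_{\I}=|\I|^{-1}\sum_{t\in\I}w_{t}w_{t}'$.

\begin{assume}\label{A2}
There are constants $C_{x}$ and $\bar\rho<1$, numbers
$\rho_{T}\in[0,\bar\rho]$, integers $k=k_{T}\geq K$ and nonrandom positive
definite matrices $\Sigma$ such that $r'\Sigma^{-1}r\leq C_{x}$ and
\begin{equation}
\max_{\I:\,|\I|\geq k}P\Big(\|S_{\I}-I_{K}\|>\rho_{T}+C_{x}\sqrt{k/|\I|}\Big)=o(1/\log T).\label{gram}
\end{equation}
\end{assume}

\begin{assume}\label{A3}
$E[(r'\Sigma^{-1}x_{t})^{4}]$ is bounded uniformly in $t$ and $T$, and
$T^{-1}\sum_{t}(r'\Sigma^{-1}x_{t})^{2}\sigma_{t}^{2}\overset{p}{\to}V$ for a
constant $V\in(0,\infty)$.
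\end{assume}

\begin{proposition}\label{Prim}
Condition (\ref{gram}) holds with $k=\max(K,\lceil\log T\rceil)$ and a suitable
constant $C_{x}$ in each of the following cases.\newline
(i) Conditions (\ref{Pa}) and (\ref{Pb}) hold, and $\rho_{T}=\rho$.\newline
(ii) $\rho_{T}=0$, $E[w_{t}w_{t}']=I_{K}$ and
$w_{t}=\sum_{j\geq0}\Psi_{j}\xi_{t-j}$, where $\sum_{j}\|\Psi_{j}\|$ is bounded
and all elements of all $\xi_{t}$ are independent, standardized and uniformly
sub-Gaussian. An intercept may be appended to $w_{t}$.
\end{proposition}

\section{Appendix: Least Favorable Feedback}\label{AppB}

Fix $T,K,\rho,\delta,L$ as in Theorem \ref{TH2}, and put
\[
t_{0}=T-L,\qquad q=K-2\geq K/2,\qquad\varrho=\rho/4,\qquad
\omega=\frac{\varrho^{2}K}{176\,T},\qquad\Xi=\delta^{2}e^{\kappa L}.
\]
Write $x_{t}=(d_{t},z_{t}')'$ and $\beta=(s\delta,b')'$, where $s=\pm1$ and
$z_{t},b\in\mathbb{R}^{K-1}$. In this appendix $C$ is an absolute constant.

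\paragraph{State variables.}
We define vectors $\bar b_{t},D_{t}$ and matrices $\Lambda_{t}$ recursively.
They are functions of the observed data and do not depend on $s$ or $b$. Let
$\bar b_{0}=D_{0}=0$, $\Lambda_{0}=TI_{K-1}$ and $\Delta_{t}=(\delta,D_{t}')'$.
Call date $t$ \emph{active} if $t>t_{0}$ and
\[
\|\Delta_{\tau}\|^{2}\leq\omega\quad\text{and}\quad\|\Lambda_{\tau}\|\leq11T
\qquad\text{for }\tau=t_{0},\ldots,t-1.
\]
Choose, measurably in $D_{t-1}$, an orthogonal matrix $[p_{t},U_{t}]$ of order
$K-1$, where $U_{t}$ has $q$ columns and $U_{t}'D_{t-1}=0$. Then
$x_{t}^{(1)}=(d_{t},p_{t}'z_{t})'$ and $x_{t}^{(2)}=U_{t}'z_{t}$ are
orthonormal coordinates of $x_{t}$. Given the past, the quantities
\[
g_{t}=x_{t}'\Delta_{t-1},\qquad
\phi_{t}=\frac{g_{t}}{q}\,1\big\{t\text{ is active},\ g_{t}^{2}\leq q\|\Delta_{t-1}\|^{2}\big\}
\]
depend on $x_{t}^{(1)}$ only. The updates are
\begin{align}
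D_{t}^{-}&=D_{t-1}-\phi_{t}U_{t}x_{t}^{(2)},&
\Lambda_{t}^{-}&=(\Lambda_{t-1}^{-1}-\phi_{t}^{2}U_{t}U_{t}')^{-1},\nonumber\\
e_{t}&=\delta d_{t}+z_{t}'D_{t}^{-}=g_{t}-\phi_{t}\|x_{t}^{(2)}\|^{2},&
\Lambda_{t}&=\Lambda_{t}^{-}+z_{t}z_{t}',\label{update}\\
D_{t}&=D_{t}^{-}-\Lambda_{t}^{-1}z_{t}e_{t},&
\bar b_{t}&=\bar b_{t-1}+\Lambda_{t}^{-1}z_{t}(y_{t}-z_{t}'\bar b_{t-1}).\nonumber
\end{align}
By construction
\begin{equation}
\phi_{t}^{2}\|\Lambda_{t-1}\|\leq11T\omega/q\leq\varrho^{2}/8<1/2.\label{small}
\end{equation}
The updates are therefore well defined, and
$\Lambda_{t}\succeq\Lambda_{t}^{-}\succeq\Lambda_{t-1}\succeq TI_{K-1}$.

\paragraph{The data generating process.}
Let $\tilde b_{t}=b-\bar b_{t}-sD_{t}$. Given $(s,b)$ and the past, draw in turn
\begin{equation}
\begin{aligned}
x_{t}^{(1)}&\sim N(0,I_{2}),\\
x_{t}^{(2)}&\sim N\big(-s\phi_{t}U_{t}'\Lambda_{t-1}\tilde b_{t-1},\ I_{q}-\phi_{t}^{2}U_{t}'\Lambda_{t-1}U_{t}\big),\\
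y_{t}&\sim N(s\delta d_{t}+z_{t}'b,\ 1).
\end{aligned}\label{dgp}
\end{equation}
Let $Q_{s}$ be the law of the data when $b\sim N(0,T^{-1}I_{K-1})$.

\begin{lem}\label{Filter}
Under $Q_{s}$ the conditional law of $b$ given $\F_{t}$ is
$N(\bar b_{t}+sD_{t},\Lambda_{t}^{-1})$. Furthermore
\[
x_{t}\,|\,\F_{t-1}\sim N(0,I_{K}),\qquad
y_{t}\,|\,\B_{t}\sim N\big(z_{t}'\bar b_{t-1}+se_{t},\ 1+z_{t}'(\Lambda_{t}^{-})^{-1}z_{t}\big).
\]
\end{lem}

\begin{proof}
The first claim holds for $t=0$. Suppose it holds for $t-1$. The vector
$x_{t}^{(1)}$ is independent of $b$ and the past. Given $\F_{t-1}$ and
$x_{t}^{(1)}$, the pair $(\tilde b_{t-1},x_{t}^{(2)})$ is therefore jointly
normal with mean zero. Its variance matrices are $\Lambda_{t-1}^{-1}$ and
$I_{q}$, and its cross covariance is $-s\phi_{t}U_{t}$. Hence $x_{t}$ is
standard normal given $\F_{t-1}$, and
$b\,|\,\B_{t}\sim N(\bar b_{t-1}+sD_{t}^{-},(\Lambda_{t}^{-})^{-1})$. This gives
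the law of $y_{t}$. Conditioning also on $y_{t}$ gives the precision
$\Lambda_{t}$ and the mean
\[
\bar b_{t-1}+sD_{t}^{-}+\Lambda_{t}^{-1}z_{t}(y_{t}-z_{t}'\bar b_{t-1}-se_{t})=\bar b_{t}+sD_{t}.\qedhere
\]
\end{proof}

The sign $s$ thus enters the law of the data only through the terms $se_{t}$.
The next lemma shows that these are small at active dates. Let $A_{t}$ be the
indicator that $t$ is active, with the convention $A_{t_{0}}=1$, and let
$\mathcal{A}$ be the event that all dates after $t_{0}$ are active.

\begin{lem}\label{Growth}
Under either $Q_{s}$,
\[
E\sum_{t>t_{0}}A_{t}e_{t}^{2}\leq10\,\Xi,\qquad
Q_{s}(\mathcal{A}^{c})\leq\frac{C\,\Xi\,T}{\rho^{2}K}+e^{-T/2}.
\]
\end{lem}

\begin{proof}
By Lemma \ref{Filter} the $x_{t}$ are i.i.d.\ $N(0,I_{K})$. For $t\leq t_{0}$
we have $\phi_{t}=0$, and (\ref{update}) gives
$\Lambda_{t}D_{t}=\Lambda_{t-1}D_{t-1}-\delta z_{t}d_{t}$. Stacking the first
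$t_{0}$ observations, $D_{t_{0}}=-\delta(TI+Z'Z)^{-1}Z'd$. Since $d$ is
independent of $Z$ and $\lambda/(T+\lambda)^{2}\leq1/(4T)$ for $\lambda\geq0$,
\[
E\|\Delta_{t_{0}}\|^{2}\leq\delta^{2}\{1+K/(4T)\}\leq2\delta^{2}.
\]

Now let $t$ be active. Given $\F_{t-1}$, the variable $g_{t}$ is
$N(0,\|\Delta_{t-1}\|^{2})$ and independent of
$\|x_{t}^{(2)}\|^{2}\sim\chi_{q}^{2}$. If $g_{t}^{2}\leq q\|\Delta_{t-1}\|^{2}$,
then $e_{t}=g_{t}(1-\|x_{t}^{(2)}\|^{2}/q)$. Otherwise
$e_{t}^{2}=g_{t}^{2}\leq g_{t}^{4}/(q\|\Delta_{t-1}\|^{2})$. Consequently
\begin{equation}
E[e_{t}^{2}|\F_{t-1}]\leq(2+3)\|\Delta_{t-1}\|^{2}/q,\qquad
E[\phi_{t}^{2}|\F_{t-1}]\leq\|\Delta_{t-1}\|^{2}/q^{2}.\label{onestep}
\end{equation}
Because $U_{t}'D_{t-1}=0$, we have
$\delta^{2}+\|D_{t}^{-}\|^{2}=\|\Delta_{t-1}\|^{2}+\phi_{t}^{2}\|x_{t}^{(2)}\|^{2}$,
which has conditional mean at most $(1+1/q)\|\Delta_{t-1}\|^{2}$. With
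$h^{2}=z_{t}'(\Lambda_{t}^{-})^{-1}z_{t}$, the Sherman--Morrison formula gives
$\|\Lambda_{t}^{-1}z_{t}\|\leq T^{-1/2}h/(1+h^{2})\leq1/(2\sqrt T)$.
Minkowski's inequality now yields
\[
E[\|\Delta_{t}\|^{2}|\F_{t-1}]\leq
\Big(1+\frac{1}{2q}+\frac12\sqrt{\frac{5}{qT}}\Big)^{2}\|\Delta_{t-1}\|^{2}
\leq e^{\kappa}\|\Delta_{t-1}\|^{2}.
\]
For $t>t_{0}$ the indicator $A_{t}$ is $\F_{t-1}$-measurable and
$A_{t}\leq A_{t-1}$. Hence $e^{-\kappa(t-t_{0})}A_{t}\|\Delta_{t}\|^{2}$,
$t\geq t_{0}$, is a nonnegative supermartingale with initial mean at most
$2\delta^{2}$. Summing a geometric series, using $\kappa\geq1/q$, and applying
the maximal inequality, we obtain
\begin{equation}
E\sum_{t>t_{0}}A_{t}\|\Delta_{t-1}\|^{2}\leq2q\,\Xi,\qquad
Q_{s}\Big(\max_{t_{0}\leq t\leq T}A_{t}\|\Delta_{t}\|^{2}>\omega\Big)\leq2\,\Xi/\omega.\label{sums}
\end{equation}
Together with (\ref{onestep}) this proves the first claim and shows that
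$E\sum_{t}\phi_{t}^{2}\leq2\Xi/q$.

At active dates (\ref{small}) implies
$\Lambda_{t}^{-}\preceq(\Lambda_{t-1}^{-1}-\phi_{t}^{2}I)^{-1}\preceq\Lambda_{t-1}+2\phi_{t}^{2}(11T)^{2}I$.
At other dates $\Lambda_{t}^{-}=\Lambda_{t-1}$. Thus
\[
\max_{t}\|\Lambda_{t}\|\leq T+\Big\|\sum_{t=1}^{T}z_{t}z_{t}'\Big\|+242\,T^{2}\sum_{t}\phi_{t}^{2}.
\]
The norm of a $T\times(K-1)$ standard normal matrix exceeds $\sqrt T+\sqrt K+a$
with probability at most $e^{-a^{2}/2}$ (Davidson and Szarek, 2001, Theorem
II.13). The second term therefore exceeds $9T$ with probability at most
$e^{-T/2}$. By Markov's inequality the third exceeds $T$ with probability at
most $484\,\Xi T/q$. If $t$ is the first inactive date after $t_{0}$, then
$A_{t-1}\|\Delta_{t-1}\|^{2}>\omega$ or $\|\Lambda_{t-1}\|>11T$. These bounds
and (\ref{sums}) prove the second claim.
\end{proof}

For fixed $b$ the feedback in (\ref{dgp}) can occasionally be too strong for
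the benchmark class. Let $P_{s,b}$ be the law generated by (\ref{dgp}), except
that $x_{t}$ is drawn from $N(0,I_{K})$ at every date at which
\begin{equation}
\tilde b_{t-1}'\Lambda_{t-1}\tilde b_{t-1}>4K.\label{bad}
\end{equation}
The state variables remain the same functions of the data.

\begin{lem}\label{Member}
For all $s$ and $b$, $P_{s,b}\in\PP_{T}(\rho)$ with $\Sigma=I_{K}$ and
$\theta=s\delta$.
\end{lem}

\begin{proof}
By (\ref{dgp}), $u_{t}$ is $N(0,1)$ and independent of $\B_{t}$. Condition on
$\F_{t-1}$ and drop the time subscripts. Let $X=g/\|\Delta\|\sim N(0,1)$ and
$\bar X=X1\{X^{2}\leq q\}$. We can write
\[
x^{(2)}=\bar X\mu+(I_{q}-\bar X^{2}\Gamma)^{1/2}\zeta,
\]
where $\zeta\sim N(0,I_{q})$ is independent of $x^{(1)}$. If the date is
inactive or (\ref{bad}) holds, then $\mu=0$ and $\Gamma=0$. Otherwise
$\mu=-s\|\Delta\|U'\Lambda\tilde b/q$ and
$\Gamma=\|\Delta\|^{2}U'\Lambda U/q^{2}$. In all cases
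\[
\|\mu\|^{2}\leq\omega\cdot11T\cdot4K/q^{2}\leq\varrho^{2},\qquad q\|\Gamma\|\leq\varrho^{2}.
\]

The matrix $E[x^{(1)}x^{(2)\prime}]=E[x^{(1)}\bar X]\mu'$ has norm at most
$\varrho$, and $E[x^{(2)}x^{(2)\prime}]-I_{q}=E[\bar X^{2}](\mu\mu'-\Gamma)$ has
norm at most $\varrho^{2}$. As $\varrho+\varrho^{2}\leq\rho$, (\ref{Pa}) holds.

Next consider the norm $\|Y\|_{\psi}=\inf\{c>0:E\exp(Y^{2}/c^{2})\leq2\}$,
which equals $\sqrt{8/3}$ for a standard normal variable. For a unit vector
$(v_{1}',v_{2}')'$, the variable $v_{2}'(I_{q}-\bar X^{2}\Gamma)^{1/2}\zeta$ is,
given $x^{(1)}$, centered normal with variance at most $\|v_{2}\|^{2}$. Hence
\[
\|v_{1}'x^{(1)}+v_{2}'x^{(2)}\|_{\psi}\leq(\|v_{1}\|+\varrho+\|v_{2}\|)\sqrt{8/3}
\leq(\sqrt2+1/4)\sqrt{8/3}<3,
\]
which is (\ref{Pb}).

Finally, let $x^{\circ}$ be the standard normal vector with coordinates
$(x^{(1)},\zeta)$. Since $\bar X^{2}\|\Gamma\|\leq|X|\varrho^{2}/\sqrt q$, we
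have $\|x-x^{\circ}\|\leq|X|(\varrho+\varrho^{2}\|\zeta\|/\sqrt q)$, and the
right hand side has $L_{4}$ norm at most one. The $L_{4}$ norm of
$\|x^{\circ}\|$ is at most $3^{1/4}\sqrt K$. The $L_{2}$ norm of $\|x\|^{2}-K$
is therefore at most $\sqrt{2K}+2\cdot3^{1/4}\sqrt K+1\leq6\sqrt K$, which gives
(\ref{Pc}).
\end{proof}

\section{Appendix: Proofs}\label{AppC}

Below, $c$ and $C$ are positive constants that depend only on the constants in
the assumptions, and asymptotic inequalities are meant for large $T$. When the
pilot Gram matrix is nonsingular, $\hat\theta$, $\theta$ and the $c_{t}$ are
unchanged if $(x_{t},r,\beta)$ is replaced by
$(\Sigma^{-1/2}x_{t},\Sigma^{-1/2}r,\Sigma^{1/2}\beta)$. This event will have
probability tending to one. In the analysis of the estimator we therefore take
$\Sigma=I_{K}$ and $\|r\|\leq C$, with $\|r\|=1$ in the benchmark class.

\subsection{Martingale Difference Representation}\label{MDR}

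Step (3) of Algorithm \ref{Alg} can be written as
\[
\hat\beta_{j}-\beta=(I_{K}-HG_{j})(\hat\beta_{j+1}-\beta)+\nu_{j}^{-1}H\sum\nolimits_{t\in\I_{j}}x_{t}u_{t}.
\]
By (\ref{weights}) this implies
$r_{j}'(\hat\beta_{j}-\beta)=r_{j+1}'(\hat\beta_{j+1}-\beta)+\sum_{t\in\I_{j}}c_{t}u_{t}$.
Summing over $j$ gives (\ref{rep}). Both $H$ and $r_{j}$ depend only on
regressors dated before $\I_{j}$, so $c_{t}$ is $\B_{t}$-measurable. With
$a_{j}=H^{1/2}r_{j}$ and $M_{j}=H^{1/2}G_{j}H^{1/2}$ we have
\begin{equation}
a_{j+1}=(I_{K}-M_{j})a_{j},\qquad\sum\nolimits_{t\in\I_{j}}c_{t}^{2}=a_{j}'M_{j}a_{j}/\nu_{j}.\label{arec}
\end{equation}
We also note that $\nu_{j}\geq\max\{m,N/(j+1)^{2}\}$ for $0\leq j\leq J$.

\subsection{Lemmas}

\begin{lem}\label{Leng}
Suppose Assumption \ref{A1} holds. If $h_{t}$ are $\B_{t}$-measurable vectors
with $\sum_{t}\|h_{t}\|^{2}=O_{p}(b_{T})$, then
$\|\sum_{t}h_{t}u_{t}\|=O_{p}(b_{T}^{1/2})$. If Assumption \ref{A2} also holds
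and $k/T\to0$, then $\|\tilde\beta-\beta\|^{2}$ and
$T^{-1}\sum_{t}(\hat u_{t}-u_{t})^{2}$ are $O_{p}(K/T)$.
\end{lem}

\begin{proof}
Replace $h_{t}$ by $h_{t}1\{\sum_{s\leq t}\|h_{s}\|^{2}\leq Mb_{T}\}$. For large
$M$ this changes the sum with small probability, and the new sum is a
martingale with second moment at most $C_{u}^{1/2}Mb_{T}$. This proves the
first claim. Under Assumption \ref{A2} the eigenvalues of
$T^{-1}\sum_{t}x_{t}x_{t}'$ lie in $[c,2]$ with probability tending to one.
Then $\sum_{t}\|x_{t}\|^{2}\leq2KT$, and the second claim follows by taking
$h_{t}=x_{t}$.
\end{proof}

\begin{lem}\label{Blocks}
Suppose Assumption \ref{A2} holds, $1\leq J=O(\log T)$, the tuning is
(\ref{tune2}) with $\eps\to0$, and $L\leq T-4N$. Then
$\eps T\leq N\leq2\eps T$. There is an event $\mathcal{E}\in\F_{T-L}$ with
$P(\mathcal{E})\to1$ on which $\|S_{\I}-I_{K}\|\leq C\eps$ for the pilot block
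and for $\I_{0},\ldots,\I_{J}$, and on which
\[
\|H-I_{K}\|\leq C\eps,\qquad\|a_{J+1}\|\leq e^{-J},\qquad
\sum_{t\in\I_{0}}\Big(c_{t}-\frac{r'x_{t}}{\nu_{0}}\Big)^{2}+\sum_{j=1}^{J}\sum_{t\in\I_{j}}c_{t}^{2}\leq\frac{C\eps}{T}.
\]
\end{lem}

\begin{proof}
We have $m\geq\eps T/J\geq k/\eps^{2}\geq1$, which gives the bounds on $N$. Let
$\mathcal{E}$ be the event that $\|S_{\I}-I_{K}\|\leq(1+C_{x})\eps$ for the
$J+2$ blocks in question. Each has length at least $m$, so $P(\mathcal{E})\to1$
by (\ref{gram}) and a union bound. On $\mathcal{E}$ we have
$\|H-I_{K}\|\leq C\eps$ and $\|M_{j}-I_{K}\|\leq C\eps$ for $j\leq J$. By
(\ref{arec}), $\|a_{j}\|\leq C(C\eps)^{j}$ for $j\leq J+1$, which gives the
bound on $a_{J+1}$. The first sum equals
$r'(H-I_{K})G_{0}(H-I_{K})r/\nu_{0}\leq C\eps^{2}/N$. The second is at most
$CN^{-1}\sum_{j\geq1}(j+1)^{2}(C\eps)^{2j}\leq C\eps^{2}/N$.
\end{proof}

\begin{lem}\label{Single}
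In addition to the conditions of Lemma \ref{Blocks}, suppose that the law
belongs to $\PP_{T}(\rho_{T})$ and that $K^{-1/2}\leq\eps$. Then
\[
\sum_{t>T-L}c_{t}^{2}=O_{p}(e^{-2J}/K),\qquad
\|r_{J+L+1}\|=O_{p}\big(\exp\{-(1-C\eps)L/(2K)\}\big).
\]
\end{lem}

\begin{proof}
Let $\I_{j}=\{t\}$ with $j>J$, and put $v_{t}=H^{1/2}x_{t}$. Then
$c_{t}=v_{t}'a_{j}/K$ and $a_{j+1}=a_{j}-c_{t}v_{t}$, so that
\[
\|a_{j+1}\|^{2}=\|a_{j}\|^{2}-\frac{(v_{t}'a_{j})^{2}}{K}
+\frac{(v_{t}'a_{j})^{2}}{K}\Big(\frac{\|v_{t}\|^{2}}{K}-1\Big).
\]
The event $\mathcal{E}$ and the variables $H$ and $a_{j}$ are
$\F_{t-1}$-measurable. On $\mathcal{E}$, conditions (\ref{Pa})--(\ref{Pc}) and
$\|H-I_{K}\|\leq C\eps$ give
\begin{gather*}
\big|E[(v_{t}'a_{j})^{2}|\F_{t-1}]-\|a_{j}\|^{2}\big|\leq C\eps\|a_{j}\|^{2},\qquad
E[(v_{t}'a_{j})^{4}|\F_{t-1}]\leq C\|a_{j}\|^{4},\\
E[(\|v_{t}\|^{2}/K-1)^{2}|\F_{t-1}]\leq C\eps^{2}.
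\end{gather*}
By the Cauchy--Schwarz inequality,
$E[\|a_{j+1}\|^{2}|\F_{t-1}]\leq\{1-(1-C\eps)/K\}\|a_{j}\|^{2}$ on
$\mathcal{E}$. Hence
\[
E[1_{\mathcal{E}}\|a_{J+1+i}\|^{2}]\leq e^{-2J}\{1-(1-C\eps)/K\}^{i},\qquad i=0,\ldots,L.
\]
Taking $i=L$ proves the second claim. Since
$E[c_{t}^{2}|\F_{t-1}]\leq2\|a_{j}\|^{2}/K^{2}$ on $\mathcal{E}$, summing over
$i$ proves the first.
\end{proof}

\subsection{Main Results}

\begin{proof}[Proof of Proposition \ref{Prim}]
Let $\bar S_{\I}=|\I|^{-1}\sum_{t\in\I}E[w_{t}w_{t}'|\F_{t-1}]$ in case (i) and
$\bar S_{\I}=I_{K}$ in case (ii), so that $\|\bar S_{\I}-I_{K}\|\leq\rho_{T}$.
We claim that for each unit vector $v$ and each $a>0$,
\begin{equation}
P\big(|v'(S_{\I}-\bar S_{\I})v|>a\big)\leq2\exp\{-c|\I|\min(a,a^{2})\}.\label{bern}
\end{equation}
In case (i), (\ref{Pb}) implies that the conditionally centered variables
$(v'w_{t})^{2}$ have conditional moment generating function at most
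$e^{C\lambda^{2}}$ for $|\lambda|\leq c$. Iterated expectations and Chernoff's
bound give (\ref{bern}). In case (ii), $(v'w_{t})_{t\in\I}=W\xi$, where $\xi$
stacks the innovations, $\|W\|\leq\sum_{j}\|\Psi_{j}\|$, and the squared
Frobenius norm is $\|W\|_{F}^{2}=|\I|$. The Hanson--Wright inequality (Rudelson
and Vershynin, 2013, Theorem 1.1) states that
\[
P(|\xi'B\xi-E\xi'B\xi|>x)\leq2\exp\{-c\min(x^{2}/\|B\|_{F}^{2},\,x/\|B\|)\}.
\]
We apply it with $B=W'W$ to finite truncations of $\xi$ and pass to the limit,
which gives (\ref{bern}).

The unit sphere has a $1/4$-net with at most $9^{K}$ points, and the norm of a
symmetric matrix is at most twice the largest absolute value of its quadratic
form on the net. Take $a=C_{1}\sqrt{k/|\I|}$ with $C_{1}\geq1$. For
$|\I|\geq k$ we have $|\I|\min(a,a^{2})\geq C_{1}k$, and so
$P(\|S_{\I}-\bar S_{\I}\|>2a)\leq2\cdot9^{K}e^{-cC_{1}k}\leq2/T$ if $C_{1}$ is
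large. An intercept adds the sample mean of $w_{t}$ as an off-diagonal block.
Its projection on any unit vector is sub-Gaussian with variance proxy $C/|\I|$,
and the same net argument applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TH1}]
Let $\rho'=(1+\bar\rho)/2$ and $\chi=(1+\rho')/(1-\rho')$, and let $M$ be a
positive integer with $C_{x}/\sqrt M\leq\rho'-\bar\rho$. Choose
\begin{equation}
\eta=1/\chi,\qquad J=\min\big\{\lceil\chi^{2}\log T\rceil,\lfloor T/(4Mk)\rfloor\big\},\qquad
m=\lfloor T/(4J)\rfloor.\label{tune1}
\end{equation}
Then $m\geq Mk$ and $T/8\leq N\leq T/4$. By (\ref{gram}), with probability
tending to one the Gram matrices of all $J+2$ blocks have eigenvalues in
$[1-\rho',1+\rho']$. On this event the eigenvalues of $H$ lie in $[c,C]$ and
those of each $M_{j}$ lie in $[\chi^{-2},1]$. With $\lambda=1-\chi^{-2}$,
(\ref{arec}) gives $\|a_{j}\|\leq C\lambda^{j}$, and therefore
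\[
\sum_{t}c_{t}^{2}\leq\frac{C}{N}\sum_{j\geq0}(j+1)^{2}\lambda^{2j}\leq\frac{C}{T},\qquad
\|r_{J+1}\|\leq Ce^{-J/\chi^{2}}\leq C(T^{-1}+e^{-cT/k}).
\]
The result follows from (\ref{rep}) and Lemma \ref{Leng}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TH2}]
Let $\bar P_{s}$ be the mixture of the $P_{s,b}$ with respect to
$N(0,T^{-1}I_{K-1})$ conditioned on $\|b\|^{2}\leq4K/T$. By Lemma \ref{Member}
its components have the stated properties. Under $Q_{s}$ the left hand side of
(\ref{bad}) is $\chi_{K-1}^{2}$ by Lemma \ref{Filter}, and
$P(\chi_{K-1}^{2}>4K)\leq e^{-K/2}$ by Chernoff's bound. The processes defining
$Q_{s}$ and $P_{s,b}$ can be coupled to agree until (\ref{bad}) first occurs,
and the conditioning changes the law of $b$ by at most $e^{-K/2}$ in total
variation. Hence
\begin{equation}
\TV(\bar P_{s},Q_{s})\leq(T+1)e^{-K/2}.\label{tv1}
\end{equation}

To compare $Q_{+}$ and $Q_{-}$ we use two auxiliary laws built from the
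transition kernels in Lemma \ref{Filter}. The law $R$ uses the kernels of
$Q_{-}$ up to date $t_{0}$ and those of $Q_{+}$ afterwards. The law $R'$ uses
the kernels of $Q_{+}$ at active dates and those of $Q_{-}$ at all other dates.

Since $Q_{+}$ and $R$ have the same kernels after $t_{0}$, their distance is
that between the laws of the first $t_{0}$ observations under $Q_{+}$ and
$Q_{-}$. In those periods the joint law of $b$ and the regressors does not
depend on $s$, and given these variables the outcome vector is
$N(Zb+s\delta d,I_{t_{0}})$. By concavity of $x\mapsto\Phi(\delta\sqrt x)$,
\begin{equation}
\TV(Q_{+},R)\leq E[2\Phi(\delta\|d\|)-1]\leq2\Phi(\delta\sqrt{t_{0}})-1.\label{tv2}
\end{equation}

The kernels of $Q_{-}$ and $R'$ differ only in the mean of $y_{t}$ at active
dates. The difference is $2e_{t}$ and the common variance is at least one. By
the chain rule and Lemma \ref{Growth}, the Kullback--Leibler divergence
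satisfies
$\operatorname{KL}(Q_{-}\|R')\leq2E\sum_{t>t_{0}}A_{t}e_{t}^{2}\leq20\,\Xi$.
Pinsker's inequality gives $\TV(Q_{-},R')\leq\sqrt{10\,\Xi}$. The laws $R$ and
$R'$ agree on subsets of $\mathcal{A}$, so for every event $B$,
\[
Q_{-}(B)-R(B)\leq Q_{-}(\mathcal{A}^{c})+Q_{-}(B\cap\mathcal{A})-R'(B\cap\mathcal{A}).
\]
By Lemma \ref{Growth} again,
\begin{equation}
\TV(Q_{-},R)\leq\frac{C\,\Xi\,T}{\rho^{2}K}+e^{-T/2}+\sqrt{10\,\Xi}.\label{tv3}
\end{equation}
We may assume that $\Xi T/(\rho^{2}K)\leq1$, since (\ref{TVbound}) is otherwise
trivial. Then (\ref{TVbound}) follows from (\ref{tv1})--(\ref{tv3}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR}]
If $K/T\to0$, Proposition \ref{Prim} and Theorem \ref{TH1} show that one
estimator is consistent along every sequence of laws in $\PP_{T}(\rho)$. This
is uniform consistency. Otherwise $T/K$, and hence $\kappa T$, is bounded along
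a subsequence. Theorem \ref{TH2} with $L=T$ and a small fixed $\delta$ then
gives $\TV(\bar P_{+},\bar P_{-})\leq1/2$ for large $T$ in this subsequence.
The sign of a uniformly consistent estimator would distinguish the two mixtures
with error probabilities tending to zero, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TH3}]
Here $\eps\to0$, so Lemma \ref{Blocks} applies. There are
$T-\nu_{0}\leq6\eps T$ dates outside $\I_{0}$. On $\mathcal{E}$ it follows that
$\sum_{t\notin\I_{0}}(r'x_{t}/T)^{2}\leq C\eps/T$ and
$(\nu_{0}^{-1}-T^{-1})^{2}\sum_{t\in\I_{0}}(r'x_{t})^{2}\leq C\eps^{2}/T$.
Combining these bounds with Lemma \ref{Blocks},
\begin{equation}
\sum_{t=1}^{T}(c_{t}-r'x_{t}/T)^{2}=O_{p}(\eps/T).\label{close}
\end{equation}
Also $\|r_{J+1}\|\leq Ce^{-J}\leq C/T$ on $\mathcal{E}$. The expansion now
follows from (\ref{rep}) and Lemma \ref{Leng}.

The variables $\psi_{t}=r'x_{t}u_{t}$ are martingale differences with bounded
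fourth moments, and their average conditional variance tends to the constant
$V$. The martingale central limit theorem (Hall and Heyde, 1980, Corollary 3.1)
gives $T^{-1/2}\sum_{t}\psi_{t}\overset{d}{\to}N(0,V)$.

Let $\hat\psi_{t}=Tc_{t}\hat u_{t}$, so that
$\hat\psi_{t}-\psi_{t}=(Tc_{t}-r'x_{t})\hat u_{t}+r'x_{t}(\hat u_{t}-u_{t})$.
We have $\sum_{t}\hat u_{t}^{2}\leq\sum_{t}u_{t}^{2}=O_{p}(T)$ and
$K/T\leq\eps$. By (\ref{close}), Lemma \ref{Leng} and the Cauchy--Schwarz
inequality, $T^{-1}\sum_{t}|\hat\psi_{t}-\psi_{t}|=O_{p}(\eps^{1/2})$. The
function $x\mapsto\min(x^{2},\eps^{-1/2})$ has Lipschitz constant
$2\eps^{-1/4}$ and differs from $x^{2}$ by at most $\eps^{1/2}x^{4}$. Hence
$\hat V=T^{-1}\sum_{t}\psi_{t}^{2}+o_{p}(1)$. Finally,
$\psi_{t}^{2}-(r'x_{t})^{2}\sigma_{t}^{2}$ is a martingale difference with
bounded variance, so $\hat V\overset{p}{\to}V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TH4}]
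\emph{Upper bounds.} We argue along an arbitrary sequence of laws in
$\PP_{T}(\rho_{T})$, which gives uniformity. By Proposition \ref{Prim} and
(\ref{Pb}), Assumptions \ref{A2} and \ref{A3} hold with
$k=\max(K,\lceil\log T\rceil)$ and $V=1$. The case $\gamma=0$ is thus covered
by Theorem \ref{TH3}.

In the remaining cases $K\geq cT/\log T$, so that $k=K$. Take
$J=\lceil\log(T/K)\rceil$ and the tuning (\ref{tune2}). Then $\eps\to0$ and
$\eps\geq c(\log T)^{-1/3}\geq K^{-1/2}$. For any $L\leq T-4N$, (\ref{rep}),
Lemmas \ref{Leng}--\ref{Single} and $e^{-2J}/K\leq K/T^{2}$ give
\begin{equation}
\hat\theta-\theta=\nu_{0}^{-1}\sum_{t\in\I_{0}}r'x_{t}u_{t}+o_{p}(T^{-1/2})
+o_{p}\big(\exp\{-(1-C\eps)L/(2K)\}\big).\label{final}
\end{equation}

In case (i) let $L=\lceil(1+\sqrt\eps)K\log T\rceil$. Then $L\leq T-4N$,
$\nu_{0}/T\to1-\gamma$, and the last term of (\ref{final}) is
$o_{p}(T^{-1/2})$. Since $r'G_{0}r\overset{p}{\to}1$, the martingale central
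limit theorem gives $\sqrt{\nu_{0}}(\hat\theta-\theta)\overset{d}{\to}N(0,1)$.
This proves the limit law and the upper bound on $\ell_{T}$.

In case (ii) let $L=T-4N=(1-o(1))T$. The first term of (\ref{final}) is
$O_{p}(N^{-1/2})$, and $N\geq\eps T=T^{1-o(1)}$. As $\log T\geq(1-o(1))T/K$, we
obtain $\hat\theta-\theta=O_{p}(h_{T})$ for a nonrandom sequence
$h_{T}=\exp\{-(1-o(1))T/(2K)\}$ that does not depend on the law. Since
$T/K\to\infty$, it follows that $\ell_{T}(\rho_{T})\leq(T/K)h_{T}$ for large
$T$. This is of the stated form.

\emph{Lower bounds.} Suppose an estimator $\bar\theta$ meets the requirement in
the definition of $\ell_{T}$ with $h<\delta$. Then
$\bar P_{+}(\bar\theta\leq0)\leq\alpha$ and $\bar P_{-}(\bar\theta>0)\leq\alpha$.
Therefore
\begin{equation}
\TV(\bar P_{+},\bar P_{-})<1-2\alpha\quad\text{implies}\quad\ell_{T}(\rho_{T})\geq\delta.\label{lecam}
\end{equation}
Fix $0<a<\Phi^{-1}(1-\alpha)$. If $\gamma=0$, apply (\ref{lecam}) to the two
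classical Gaussian models with $\Sigma=I_{K}$ and
$\beta=(\pm a/\sqrt T,0,\ldots,0)'$. As in (\ref{tv2}) their distance is at most
$2\Phi(a)-1<1-2\alpha$. Hence $\ell_{T}(\rho_{T})\geq a/\sqrt T$, and we let
$a\uparrow\Phi^{-1}(1-\alpha)$.

In the remaining cases $\kappa K\to1$, $Te^{-K/2}\to0$ and
$T/(\rho_{T}^{2}K)\leq(T/K)^{3}\leq C\log^{3}T$. Fix $\gamma'\in(0,\gamma)$ in
case (i) and $\gamma'\in(0,1)$ in case (ii). Apply Theorem \ref{TH2} with
$L=\lfloor\gamma'T\rfloor$ and $\delta=a/\sqrt{T-L}$. Then
$\limsup\kappa L/\log T<1$, so $\delta e^{\kappa L/2}$ tends to zero at a
polynomial rate, and the right hand side of (\ref{TVbound}) tends to
$2\Phi(a)-1$. By (\ref{lecam}),
\[
\liminf\sqrt T\,\ell_{T}(\rho_{T})\geq a/\sqrt{1-\gamma'}.
\]
Letting $a\uparrow\Phi^{-1}(1-\alpha)$ and $\gamma'\uparrow\gamma$ completes the
proof of (i). Letting $\gamma'\uparrow1$ shows that
$\sqrt T\,\ell_{T}(\rho_{T})\to\infty$ in (ii).

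Finally, in case (ii) apply Theorem \ref{TH2} with $L=T$ and
$\delta=(K/T)^{2}e^{-\kappa T/2}$. The right hand side of (\ref{TVbound}) is at
most $C\sqrt{K/T}+CTe^{-K/2}\to0$. Hence
$\ell_{T}(\rho_{T})\geq\delta=\exp\{-(1+o(1))T/(2K)\}$.
\end{proof}

\end{document}
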